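\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ack}{Ack}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Enc}{Enc}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Simplex removal lemma]{An Ackermann-type lower bound for the simplex removal lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The removal lemma for the $d$-uniform simplex is the case of the hypergraph removal lemma that implies the theorems of Szemer\'edi and Furstenberg--Katznelson. Its proofs by the regularity method give bounds at level $d$ of the Ackermann hierarchy. We show that this level is necessary for every $d\geq 3$: there are $d$-uniform hypergraphs which are $\eps$-far from being simplex-free, but whose simplex density is at most $1/\Ack_d(c\log\frac1\eps)$. In particular, the tetrahedron removal lemma of Frankl and R\"odl requires wowzer-type bounds. The same lower bound holds for every $d$-uniform hypergraph containing a simplex.
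\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the very poor bounds in the hypergraph removal lemma cannot be avoided, even for the simplex. We begin with some notation and with the statement of that lemma. Logarithms are to base $2$, and $[n]:=\{1,\dots,n\}$. Implied constants in the $O()$ notation may depend on the uniformity $d$, and further dependence is shown by subscripts.

\begin{definition}[Simplices]
Let $J:=\{0,\dots,d\}$ and let $(V_j)_{j\in J}$ be finite non-empty sets. Write $V_J:=\prod_{j}V_j$ and $V_{-i}:=\prod_{j\neq i}V_j$, and let $x_{-i}\in V_{-i}$ denote the projection of $x\in V_J$. A \emph{simplex} of a family of sets $E_i\subseteq V_{-i}$, $i\in J$, is a point $x\in V_J$ with $x_{-i}\in E_i$ for all $i$. The family is \emph{$\eps$-removable} if all of its simplices can be destroyed by deleting at most $\eps|V_{-i}|$ elements from each $E_i$.
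\end{definition}

\begin{theorem}[Simplex removal lemma]\label{removal}\cite{rsz}, \cite{fr}, \cite{gowers-hyper}, \cite{nrs}, \cite{rsk}, \cite{tao}
For every $d\geq2$ and $\eps>0$ there is $\delta=\delta_d(\eps)>0$ such that any family with at most $\delta|V_J|$ simplices is $\eps$-removable.
\end{theorem}

The case $d=2$ is the triangle removal lemma of Ruzsa and Szemer\'edi \cite{rsz}, and the case $d=3$ goes back to Frankl and R\"odl \cite{fr}. The general case is due to Gowers \cite{gowers-hyper} and to Nagle, R\"odl, Schacht and Skokan \cite{nrs}, \cite{rsk}; a short proof was given by Tao \cite{tao}. It implies Szemer\'edi's theorem and its multidimensional extension. To describe the bounds we need the following functions.

\begin{definition}[Ackermann hierarchy]
Put $\Ack_1(n):=2^n$, and let $\Ack_{r+1}(n)$ be the result of applying $\Ack_r$ to the number $1$ a total of $n$ times. Thus $\Ack_2$ is the tower function, and $\Ack_3$ is the iterated tower or \emph{wowzer} function.
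\end{definition}

The proofs just cited use a regularity lemma whose bounds are of $\Ack_d$ type. Such bounds are necessary for regularity, as was shown by Gowers \cite{gowers-sz} for $d=2$ and by Moshkovitz and Shapira \cite{ms} for all $d$. These results say nothing about $\delta_d(\eps)$, and Tao \cite[Section 2]{tao} suggested that the removal lemma might not need such rapid growth. Fox \cite{fox} proved that one may take $1/\delta_2(\eps)\leq\Ack_2(O(\log\frac1\eps))$, and Moshkovitz and Shapira \cite{ms} proposed that $\Ack_d(O(\log\frac1\eps))$ should be attainable in general.

In the other direction, the published lower bounds that we know of are all quasi-polynomial, that is, of the form $\exp(\log^{O(1)}\frac1\eps)$. They come from the constructions of Behrend \cite{behrend} and Rankin \cite{rankin} and their variants. See \cite{hunter} for a recent improvement of the constant for triangles, \cite{gs} for the characterization of the hypergraphs with polynomial bounds, and \cite{cf} for a survey. Our main result is the following.

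\begin{theorem}[Lower bound for simplex removal]\label{main}
For every $d\geq3$ there is $c>0$ such that, for all sufficiently small $\eps>0$, there is a family $(E_i)_{i\in J}$ which is not $\eps$-removable and has at most
$$\frac{|V_J|}{\Ack_d(\lfloor c\log\frac1\eps\rfloor)}$$
simplices. Thus $1/\delta_d(\eps)\geq \Ack_d(\lfloor c\log\frac1\eps\rfloor)$ in Theorem \ref{removal}.
\end{theorem}

So the tetrahedron removal lemma admits no tower-type bound, and there is no primitive recursive bound in Theorem \ref{removal} as a function of $d$ and $1/\eps$. The upper bound proposed in \cite{ms} would be sharp, up to the constant inside $\Ack_d$. The theorem extends to other hypergraphs, including all cliques with more than $d$ vertices.

\begin{corollary}[Lower bound, non-partite version]\label{general}
Let $d\geq3$, and let $H$ be a $d$-uniform hypergraph which contains the complete $d$-uniform hypergraph on $d+1$ vertices. There is $c>0$ such that, for all sufficiently small $\eps>0$, there are arbitrarily large $n$ and $n$-vertex $d$-uniform hypergraphs which contain at most $n^{|V(H)|}/\Ack_d(\lfloor c\log\frac1\eps\rfloor)$ copies of $H$, but cannot be made $H$-free by deleting $\eps n^d$ edges.
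\end{corollary}

\begin{remark}
The hypothesis $d\geq 3$ is used in several places, and we obtain nothing for triangles. We also do not treat the special case of Theorem \ref{removal} in which each edge lies in exactly one simplex, and we claim no lower bound for Szemer\'edi's theorem itself.
\end{remark}

We use the language of communication complexity: there are $d+1$ players, and player $i$ sees $x_{-i}$. The connection between this model and Behrend's construction is due to Chandra, Furst and Lipton \cite{cfl}; see also \cite{lps}, \cite{as}. The players wish to verify a statement about $x$ that is given by a large Boolean circuit. A condition which one player can check, and which almost always holds, costs almost no edge density. We use such conditions to replace the circuit by much smaller ones, somewhat as in the composition of probabilistically checkable proofs \cite{arora}.

There are two main steps. In the first, Behrend's argument verifies arithmetic on long words, provided that the carries and a small sample of the digits are handled by a circuit of half the original size. In the second, three players verify the sampled digits by means of a shorter sample, then a still shorter one, until its length no longer depends on the size of the circuit.

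Several tools come from cryptography. These are the evaluation of circuits on additively shared data \cite{gmw}, \cite{ikos}, the use of algebraic geometry codes for multiplication \cite{cc}, and the two-server retrieval scheme of \cite{cgks}. We prove what we need of these. The only substantial result that we quote is the existence of the Garcia--Stichtenoth curves \cite{garcia}.

Section \ref{claims-sec} sets up the language. In Section \ref{statement-sec} we state the key ``compression lemma'' and deduce Theorem \ref{main} and Corollary \ref{general} from it. The last two sections prove this lemma.

\section{Claims and reductions}\label{claims-sec}

From now on $d\geq3$ is fixed. We call $x_j$ the content of \emph{vertex} $j$, and $x_{-i}$ the \emph{view} of \emph{player} $i$.

\begin{definition}[Systems]
A \emph{system} is a random point $X$ of a finite product $V_J$ such that $X_{-i}$ is uniformly distributed on $V_{-i}$ for each $i\in J$. An \emph{extension} of $X$ is a system $X'$ on a product $\prod_j(V_j\times W_j)$ whose projection to $V_J$ is $X$. Sets and functions on $V_J$ are identified with their pullbacks to the extension.
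\end{definition}

Probabilities always refer to the system. A statement made \emph{at every point} refers to the whole product, including points outside the support of the system.

A circuit has gates AND and XOR of fan-in two and may use the constant $1$. Its \emph{size} is the number of its inputs and gates. We shall use three standard facts. Sorting $n$ items of $b$ bits takes size $O(nb\log^2n)$ \cite{batcher}. Adding $n$ integers of $b$ bits takes size $O(nb)$. Multiplication and division with remainder of $b$-bit integers take size $O(b^2)$.

\begin{definition}[Claims]
An \emph{$(r,L)$-claim} is the set of points of $V_J$ accepted by a circuit of size at most $L$, each of whose inputs is an arbitrary $\{0,1\}$-valued function of at most $r$ vertices. A \emph{local condition} is a subset of $V_J$ whose membership depends only on the view of one player. No bound is placed on the complexity of a local condition.
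\end{definition}

\begin{example}\label{sum-ex}
Let $V_j=\F_2^L$, and let $X$ be uniform subject to $\sum_jX_j=0$. This is a system. The set $\{x:\sum_jx_j=0\}$ is a $(1,O(L))$-claim which has probability $1$, although its density in $V_J$ is $2^{-L}$.
\end{example}

\begin{definition}[Reductions]
Let $X$ be a system. A set $\Phi\subseteq V_J$ \emph{reduces with loss $\gamma$} to a set $\Phi'$ if $\Phi'$ is defined on an extension $X'$ of $X$, and there is an intersection $\Lambda$ of local conditions on that extension such that
$$\Phi'\cap\Lambda\subseteq\Phi\qquad\text{and}\qquad\P\bigl(X'\in\Phi\setminus(\Phi'\cap\Lambda)\bigr)\leq\gamma.$$
\end{definition}

Reductions can be composed, and their losses add. If $\Phi$ reduces to $\Phi'$, then $\Phi\cap\Psi$ reduces to $\Phi'\cap\Psi$ with the same loss. The intersection of an $(r,L)$-claim and an $(r,L')$-claim is an $(r,L+L'+1)$-claim.

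We build extensions by two operations. Let $z$ be a random element of a finite abelian group, possibly correlated with $X$.
\begin{itemize}
\item To \emph{store $z$ as a secret}, choose shares $(z_j)_{j\in J}$ uniformly subject to $\sum_jz_j=z$, and append $z_j$ to vertex $j$.
\item To \emph{send $z$ to player $i$}, do the same using only the vertices $j\neq i$. We then call $z$ a \emph{message}.
\end{itemize}
At an arbitrary point of the product, the value of a secret or message is defined as the sum of its shares. Unless another group is named, we encode $z$ as a bit string and use $\F_2^n$. A circuit with single-vertex inputs can then read any secret or message at cost $O(1)$ per bit, and player $i$ can read the messages sent to $i$.

Suppose that we generate a batch of secrets and messages and then share them independently. Player $i$ misses one share of every secret and of every message sent to someone else. Hence, given $X$ and the whole batch, the new variables in the view of $i$ are uniform subject only to the values of the messages sent to $i$. This gives the following criterion.
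\begin{equation}\label{privacy}
\parbox{0.85\textwidth}{The result is a system provided that, for each $i$, the messages sent to $i$ are jointly uniform and independent of $X_{-i}$.}
\end{equation}
In particular, secrets can always be stored.

Our first reduction removes the inputs that depend on several vertices, at the price of a bounded number of inputs that depend on one vertex more.

\begin{lemma}[Removing joint inputs]\label{arity}
Let $1\leq r<d$. Every $(r,L)$-claim reduces, with loss $0$, to the intersection of a $(1,O(L^2))$-claim and an $(r+1,O(1))$-claim.
\end{lemma}

\begin{proof}
Group the inputs into vectors $f_S\in\F_2^L$, one for each $r$-element set $S\subseteq J$, so that $f_S$ depends only on the vertices in $S$. Fix $b=O(1)$ with $2^b\geq32(d+1)$. By the Gilbert--Varshamov bound there is a binary linear code of dimension $L$, length $n=O(L)$ and distance at least $n/4$, where $n\geq 2^b$ is a power of two. Write its codewords as vectors in $\{\pm1\}^n$, and let $y_S$ be the codeword of $f_S$.

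Store $f_S$ as a secret. Write $\tilde f_S$ for the value of this secret at an arbitrary point, and $\tilde y_S$ for its codeword. Also store $y_S$ as a secret in $(\Z/4n\Z)^n$, with shares $e_{S,j}$. The first new claim says that the original circuit accepts the inputs $\tilde f_S$, and that $\sum_je_{S,j}=\tilde y_S$ for every $S$. It is a $(1,O(L^2))$-claim.

The residue $t_{S,j}:=\langle y_S,e_{S,j}\rangle\in\Z/4n\Z$ depends on at most $r+1$ vertices. Let $t'_{S,j}$ be the result of replacing all but its $b$ leading binary digits by zero. The second claim says that, for every $S$, the sum $\sum_jt'_{S,j}$ is within $n/8$ of $n$ modulo $4n$. It is an $(r+1,O(1))$-claim.

The rounding changes each sum by less than $n/8$. So in the extended system both claims hold whenever the original one does. Conversely, at any point where both claims hold, the integer $\langle y_S,\tilde y_S\rangle\in[-n,n]$ is within $n/4$ of $n$ modulo $4n$, and is therefore at least $3n/4$. Distinct codewords have inner product at most $n/2$. Hence $\tilde f_S=f_S$ for all $S$, and the original claim holds.
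\end{proof}

\section{Statement of compression lemma}\label{statement-sec}

Lemma \ref{arity} makes the circuit larger. It is complemented by the following result, which makes the circuit exponentially smaller.

\begin{lemma}[Compression lemma]\label{compression}
Let $0<\gamma\leq1/2$. On any system, every $(1,L)$-claim reduces with loss $\gamma$ to the intersection of a $(1,(\gamma^{-1}\log 2L)^{O(1)})$-claim and a $(2,O(1/\gamma))$-claim.
\end{lemma}

\begin{remark}
The size of the second claim does not depend on $L$, and its inputs involve only two vertices. Inputs involving $r$ vertices will then take us to level $r$ of the hierarchy, and so we reach level $d$ with only $d+1$ vertices.
\end{remark}

We postpone the proof, and first derive the results of the introduction. Let $\lambda_r(L)$ be the least $n\geq0$ with $\Ack_r(n)\geq L$. Then $\lambda_r(L)\leq\lambda_1(L)=\lceil\log L\rceil$, and $\lambda_{r+1}(L)$ is the number of applications of $\lambda_r$ needed to bring $L$ down to at most $1$.

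\begin{lemma}[Iterated compression]\label{iterate}
Let $2\leq r\leq d$ and $0<\gamma\leq 1/2$. Every $(1,L)$-claim reduces with loss $\gamma$ to an $(r,t)$-claim, where
$$t\leq\Bigl(\frac{\lambda_2(L)+1}{\gamma}\Bigr)^{O(1)}\ \text{ if }r=2,\qquad t\leq O(\lambda_r(L))+\gamma^{-O(1)}\ \text{ if }r\geq3.$$
\end{lemma}

\begin{proof}
We first count iterations. Suppose that $L_0=L$, that $\ell_n:=\lambda_{r-1}(L_n)$, and that $L_{n+1}\leq\ell_n^C$ for a constant $C$. As long as $\ell_n$ is large in terms of $C$, we have
$$\ell_{n+1}\leq\lceil C\log\ell_n\rceil\leq\ell_n/2,\qquad L_{n+2}\leq\lceil C\log\ell_n\rceil^C\leq\lambda_{r-1}(L_n).$$
Hence $\ell_n$ remains large for at most $2\lambda_r(L)$ steps. Below, $C'$ is a sufficiently large constant and $L_n$ bounds the size of the current claim with single-vertex inputs.

For $r=2$, put $\gamma':=\gamma/(2\lambda_2(L)+1)$. While $\ell_n\geq C'/\gamma'$, apply Lemma \ref{compression} with loss $\gamma'$, and set aside the resulting $(2,O(1/\gamma'))$-claim. We have $L_{n+1}\leq\ell_n^{O(1)}$, so this happens at most $2\lambda_2(L)$ times. One more application leaves a claim of size $(1/\gamma')^{O(1)}$. Intersecting it with the claims set aside gives the result.

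Now let $r\geq3$ and assume the case $r-1$. While $\ell_n\geq C'/\gamma$, apply that case with loss $1/\ell_n$, and then apply Lemma \ref{arity}. This gives a $(1,\ell_n^{O(1)})$-claim and an $(r,O(1))$-claim, and we set aside the latter. There are at most $2\lambda_r(L)$ such steps. Since the $\ell_n$ decrease geometrically, their total loss is at most $2\gamma/C'\leq\gamma/2$. Finally, the case $r-1$ with loss $\gamma/2$ turns the remaining claim into an $(r-1,\gamma^{-O(1)})$-claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Lemma \ref{compression}]
Put $q:=\lfloor c\log\frac1\eps\rfloor$ and $L:=\Ack_d(q)$. Let $\Phi$ be the claim of Example \ref{sum-ex}. Since $\Ack_d(n+1)\geq2\Ack_d(n)$, we have $\lambda_d(O(L))\leq q+O(1)$. By Lemma \ref{iterate}, $\Phi$ reduces with loss $1/2$ to a $(d,t)$-claim $\Phi'$ with $t=O(q)$. Write $X$ and $V_J$ for the extended system and its product, and $\Lambda$ for the intersection of the local conditions.

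We have $\P(X\in\Phi'\cap\Lambda)\geq1/2$. So there is an accepted assignment to the inputs of $\Phi'$ such that, with probability at least $2^{-t-1}$, the point $X$ lies in $\Lambda$ and produces this assignment. Each input depends on at most $d$ vertices, so prescribing its value is a local condition. Assign each of these conditions, and each condition in $\Lambda$, to a player who can check it. Let $E_i$ be the set of views satisfying the conditions assigned to $i$. Then
\begin{equation}\label{packing}
\P(X\text{ is a simplex})\geq2^{-t-1}.
\end{equation}
Every simplex lies in $\Phi'\cap\Lambda\subseteq\Phi$, so there are at most $2^{-L}|V_J|$ simplices. On the other hand each $X_{-i}$ is uniform, so deleting $\eps|V_{-i}|$ elements from each $E_i$ lowers the probability in \eqref{packing} by at most $(d+1)\eps$. This is less than $2^{-t-1}$ when $c$ and $\eps$ are small. Hence the family is not $\eps$-removable.
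\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
We keep the notation of the last proof. Let $H_0$ be a minimal subhypergraph of $H$ admitting a homomorphism $\psi:H\to H_0$. Every endomorphism of $H_0$ is an automorphism. Also $H_0$ contains a complete hypergraph on $d+1$ vertices, which we label by $J$.

Form $G$ with one part of size $n'$ for each vertex of $H_0$, where $n'$ is a large multiple of all the $|V_j|$. The part indexed by $j\in J$ consists of $n'/|V_j|$ clones of each element of $V_j$. Over the edge $J\setminus\{i\}$ place the blow-up of $E_i$. Over every other edge of $H_0$ place all crossing $d$-tuples.

A copy of $H$ in $G$, restricted to $H_0$ and projected to the parts, gives an automorphism of $H_0$. So the copy contains a simplex across the parts indexed by $J$. Thus there are $O_H(2^{-L}(n')^{|V(H)|})$ copies.

Now sample $X$. Map each vertex $u$ of $H$ independently to a random clone of $X_{\psi(u)}$ if $\psi(u)\in J$, and to a random element of the part $\psi(u)$ otherwise. By \eqref{packing}, for large $n'$ this gives a copy of $H$ with probability at least $2^{-t-2}$. The image of each edge of $H$ is uniform among the $(n')^d$ crossing tuples of its parts. Therefore at least $2^{-t-2}(n')^d/|E(H)|$ edges must be deleted to destroy all copies. The corollary follows on taking $c$ small.
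\end{proof}

\section{Reading random positions}

In this section we show how the players can check that a long secret list gives, with few errors, the bits held by one vertex at random positions. A \emph{test} will mean either a local condition or a requirement checked by a circuit with single-vertex inputs. Only tests of the second kind count towards circuit size.

Fix a \emph{team}, that is, a vertex $v$ and players $P,Q,R$ such that the four indices are distinct. All three players see $v$. We call $P$ the \emph{leader}.

\begin{definition}[Requests]
A \emph{pool} is a set of $2^\ell$ \emph{positions}, encoded by the strings of length $\ell$, together with a bit $x(p)$ for each position $p$. This bit is a function of the content of vertex $v$. A \emph{request} $D$ of \emph{shape} $(n,k)$ is a secret which consists, for each of $n$ given pools of equal size, of a list of $k$ pairs $(p,\xi)$, where $p$ is a position in that pool and $\xi\in\F_2$. Its \emph{error} $\err(D)$, at a point of the product, is the proportion of its $nk$ entries with $\xi\neq x(p)$.
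\end{definition}

When we generate a request we always put $\xi=x(p)$, so its error is zero on the support of the system. A \emph{new} request is one whose positions are chosen uniformly, independently of each other and of everything before. List lengths will be powers of two, and at least $32$.

We need one probabilistic estimate. Let $z_1,\dots,z_n$ be independent binomial variables, each with mean $k$ and at most $4k$ trials. Hoeffding's lemma gives $\E e^{u|z_i-k|}\leq2e^{u^2k/2}$. Taking $u=k^{-1/3}$ we obtain
\begin{equation}\label{binomial}
\P\Bigl(\sum_{i=1}^n|z_i-k|>nk^{2/3}\Bigr)\leq\bigl(2e^{-k^{1/3}/2}\bigr)^n\leq e^{-(nk)^{1/3}/4}.
\end{equation}

\begin{lemma}[Comparison]\label{compare}
Let $D,S$ be requests of shape $(n,k)$ in the same pools, and let $I\neq v$ be a player. One can store a secret, send a message to $I$, and impose tests of circuit size $O(nk(\ell+\log k)^3)$, such that the following hold.
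\begin{itemize}
\item[(i)] At every point where the tests hold, $\err(D)\leq\err(S)+2k^{-1/3}$.
\item[(ii)] The tests fail with probability at most $e^{-(nk)^{1/3}/4}$.
\item[(iii)] Condition on any earlier data that determines the function $x(\cdot)$. If the positions of $D$ and $S$ are then jointly uniform, so is the message.
\end{itemize}
\end{lemma}

We describe this operation by saying that \emph{$I$ compares $D$ with $S$}.

\begin{proof}
For each pool create $2k$ slots, and give them independent uniform labels $\sigma\in\F_2$. Store the labels as a secret. For $t\leq k$, give the $t$-th slot with label $0$, if there is one, the $t$-th position of $S$. Give the $t$-th slot with label $1$, if there is one, the $t$-th position of $D$. Give all other slots independent uniform positions. The message lists the pair $(p,x(p)+\sigma)$ for each slot. Under the hypothesis of (iii) the pairs $(p,\sigma)$ are independent and uniform, which proves (iii).

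Say that a pair $(p,\eta)$ in the message \emph{agrees} if $\eta=x(p)$. Player $I$ tests that at most $nk+nk^{2/3}$ pairs agree. The circuit tests that each slot which corresponds, by the rule above, to an entry $(p,\xi)$ of $S$ or $D$ holds the pair $(p,\xi+\sigma)$. It also tests that $\sum_i|z_i-k|\leq nk^{2/3}$, where $z_i$ is the number of labels $0$ in the $i$-th pool. Sorting the slots by label and index gives the stated circuit size. On the support of the system exactly $\sum_iz_i$ pairs agree, so (ii) follows from \eqref{binomial}.

Now suppose that the tests hold at some point. Each correct entry of $S$ and each incorrect entry of $D$ produces an agreeing pair, provided it was given a slot. The number of entries of $S$ and $D$ without a slot is $\sum_i|z_i-k|$. Therefore
$$nk(1-\err(S))+nk\err(D)-nk^{2/3}\leq nk+nk^{2/3},$$
which is (i).
\end{proof}

A single comparison does not shorten a request. The gain comes from letting two players use the same list $S$. We define three operations.

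\emph{Pairing.} Let $D_1,D_2$ be requests of shape $(n,k)$ in the same pools. Take new requests $T_1,T_2,U$ of this shape. Let $P$ compare $D_1$ with $T_1$ and $D_2$ with $T_2$. Let $Q$ compare $T_1$ with $U$, and let $R$ compare $T_2$ with $U$. The output is $U$. Where the tests hold,
\begin{equation}\label{pairing}
\max(\err(D_1),\err(D_2))\leq\err(U)+4k^{-1/3}.
\end{equation}
The messages to $P$ are made from $D_1,D_2,T_1,T_2$, and are independent of $U$. So $U$ may be used as an input to a later pairing. Each of $Q$ and $R$ receives a message made from two new requests.

\emph{Halving.} Split each list of a request $D$ of shape $(n,2k)$ into two halves, and pair the two resulting requests. The output $U$ has shape $(n,k)$, and $\err(D)\leq\err(U)+4k^{-1/3}$ where the tests hold.

\emph{Merging.} Let $D$ have shape $(4n,k)$, and unite its pools in groups of four. For each group create $4k$ slots with independent uniform labels in $[4]$. For $t\leq k$, put the $t$-th entry from the $j$-th pool in the $t$-th slot with label $j$, if there is one. Fill the other slots with label $j$ by new entries from the $j$-th pool. This gives a request $D'$ of shape $(n,4k)$, whose positions are uniform if those of $D$ are. No message is sent. The circuit reads the labels from the positions of $D'$. It tests that the slots were filled from $D$ by this rule, and that at most $4nk^{2/3}$ entries of $D$ have no slot. These tests have size $O(nk(\ell+\log k)^3)$, and by \eqref{binomial} they fail with probability at most $4e^{-(nk)^{1/3}/4}$. Where they hold, $\err(D)\leq\err(D')+k^{-1/3}$.

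\begin{remark}
Pairing needs three players who see the same vertex. Repeated halving is a discrete relative of the fact that three symmetric Cauchy variables can have a positive constant sum \cite{chen}, \cite{prww}.
\end{remark}

\begin{lemma}[Shortening a request]\label{shorten}
Let $D$ have shape $(4^h,k)$, with pools of size $2^\ell$, and let $s_1$ be a power of two with $64\leq k\leq s_1\leq2^h$. Using secrets, messages to $P,Q,R$, and tests of circuit size $O(4^hk(\ell+\log k)^3)$, one can produce a request $S$ of shape $(1,s_1)$ in the union of the pools, such that the following hold.
\begin{itemize}
\item[(i)] At every point where the tests hold, $\err(D)\leq\err(S)+O(k^{-1/3})$.
\item[(ii)] The tests fail with probability $O(e^{-s_1^{1/3}/4})$.
\item[(iii)] For each player $I\neq P$, the messages to $I$ and the positions of $S$ are jointly uniform and independent of all earlier data. If the positions of $D$ are uniform given some earlier data determining $x(\cdot)$, then so are the messages to $P$.
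\end{itemize}
\end{lemma}

\begin{proof}
Halve and then merge, and do this $h$ times. After $t$ repetitions the shape is $(4^{h-t},2^tk)$, and positions have $\ell+2t$ bits. Then halve repeatedly until the shape is $(1,s_1)$. Finally let $P$ compare the result with a new request $S$.

The list lengths increase geometrically from $k$ and then decrease geometrically to $s_1$, which gives (i). In each operation the total number of entries is a power of two, at least $s_1$, and each power occurs $O(1)$ times. This gives (ii). The $t$-th repetition has circuit size $O(2^{-t}4^hk(\ell+\log k+t)^3)$, and the sizes decrease geometrically in the final halvings. Summing gives the size bound.

For (iii), apply Lemma \ref{compare}(iii) to the messages of one player in turn. The comparisons made by $Q$ use distinct new requests, none of which is $S$, and the same is true of $R$. The comparisons made by $P$ use $D$, the requests $T_1,T_2$ of each pairing, the output of each pairing (possibly after merging), and $S$. These have independent uniform positions, and no entry is used twice.
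\end{proof}

We shall be left with many short requests, and each one separately must have small error. The next lemma achieves this with a number of two-vertex inputs that does not depend on the number of requests.

\begin{lemma}[Settling requests]\label{settle}
Let $S_1,\dots,S_n$ be requests of shape $(1,s_1)$, in possibly different pools of size at most $2^\ell$, where $\ell\geq 1$. Let $s$ be a power of two with $64\leq s\leq s_1$. One can append further variables, and impose a $(2,O(s))$-claim and tests of circuit size $(n\ell s_1)^{O(1)}$, such that the following hold.
\begin{itemize}
\item[(i)] At every point where the claim and the tests hold, $\err(S_j)=O(ns_1^{-1/3}+s^{-1/3})$ for every $j$.
\item[(ii)] The claim or a test fails with probability $O(ne^{-s_1^{1/3}/4}+e^{-s^{1/3}/4})$.
\item[(iii)] For $I\notin\{Q,R\}$, the new variables in the view of $I$ are uniform and independent of all earlier data. For $I\in\{Q,R\}$, they are uniform given any earlier data which determines $x(\cdot)$ and leaves the positions of $S_1,\dots,S_n$ jointly uniform.
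\end{itemize}
\end{lemma}

\begin{proof}
We first move to a common pool, by the two-server scheme of \cite{cgks}. Let $\Omega_j$ be the pool of $S_j$. Put
$$\Omega:=\prod_{j=1}^n(\Omega_j\times\F_2),\qquad x\bigl((p_j,t_j)_{j\in[n]}\bigr):=\sum_{j=1}^nt_jx(p_j).$$
For each entry $(p,\xi)$ of $S_j$, choose $\omega'\in\Omega$ uniformly subject to $p_j=p$, and obtain $\omega''$ from $\omega'$ by changing $t_j$. Then $x(p)=x(\omega')+x(\omega'')$. Form requests $S'_j$ and $S''_j$ with entries $(\omega',\xi')$ and $(\omega'',\xi'')$. The circuit tests the stated relations between $p,\omega',\omega''$, and that $\xi=\xi'+\xi''$. Thus $\err(S_j)\leq\err(S'_j)+\err(S''_j)$. Take a new request $U_j$ in $\Omega$. Let $Q$ compare $S'_j$ with $U_j$, and let $R$ compare $S''_j$ with $U_j$. Where the tests hold,
$$\err(S_j)\leq2\err(U_j)+4s_1^{-1/3}.$$

Pair $U_1$ with $U_2$, pair the output with $U_3$, and so on. Halve the last output until it has shape $(1,s)$, and let $P$ compare it with a new request $T$. By \eqref{pairing}, where the tests hold we have
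$$\err(U_j)\leq\err(T)+O(ns_1^{-1/3}+s^{-1/3})\quad\text{for all }j.$$
Finally append an unshared copy of the positions of $T$ to the \emph{vertex} $P$, which is the vertex that player $P$ does not see. The circuit tests that the copy is correct. For each of the $s$ positions $p$ in the copy, the bit $x(p)$ is a function of the two vertices $v$ and $P$. The $(2,O(s))$-claim says that these bits equal the corresponding bits $\xi$ of $T$. It forces $\err(T)=0$, which gives (i). The size bound and (ii) follow from Lemma \ref{compare}.

For (iii), note that if the positions of $S_j$ are uniform, then so are those of $S'_j$, and separately those of $S''_j$. Player $Q$ uses only the former and $R$ only the latter. Every other request in a comparison is new, and no player uses an entry twice. The copy of the positions of $T$ is seen only by players other than $P$, and their messages are independent of $T$. So (iii) follows from Lemma \ref{compare}(iii) and the discussion before \eqref{privacy}.
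\end{proof}

\section{Proof of compression lemma}

We now prove Lemma \ref{compression}. Let $w$ be a sufficiently large constant depending only on $d$. Let $M$ be the product of the first $w$ primes, and let $\tau$ be the least power of two with $2^\tau\geq M$. Then $M\geq2^w$, and $\tau=O(w^2)$ by Bertrand's postulate. Put
$$K:=\tau^4,\quad\theta:=M^{-3},\quad N_0:=K\tau^2,\quad N_1:=2^{12\tau},\quad k:=4\tau N_1/K.$$
The numbers $K,N_0,N_1,k$ are powers of two. As $w\to\infty$ we have
\begin{equation}\label{parameters}
k^{-1/3}=o(\theta),\qquad K^2M^2\theta=o(1).
\end{equation}
Until $w$ is fixed, implied constants do not depend on it unless this is indicated. We write $c_w$ for positive constants depending only on $w$ and $d$. Throughout, $s_1\geq k$ is a power of two.

The next two lemmas leave some requests \emph{outstanding}, each attached to a team, and their conclusions are conditional on these requests having small error. We call such a construction \emph{concealing} if the following holds for each player $I$. Given all earlier data, the new variables in the view of $I$, together with the positions of the new outstanding requests whose leader is not $I$, are jointly uniform. A concealing construction gives an extension, and a succession of concealing constructions is concealing.

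We first show how a circuit can estimate a weighted sum of long words at a cost per word that is much smaller than the length of a word.

\begin{lemma}[Weighted sums]\label{weighted}
Let $N=4^hN_1$ with $2^h\geq s_1$, and let $i\neq j$ be vertices. For $p\in[N]$ let $a_p,b_p\in\{0,\dots,M-1\}$ be functions of the vertices $i$ and $j$ respectively. Put $g_p:=\phi(a_p,b_p)$, where $\phi(a,b)$ is either $(ab\bmod M)$ or $-(a\bmod M)$. Let $m\in\{0,\dots,d\}^N$ be a secret.

There is a concealing construction with two outstanding requests of shape $(1,s_1)$, in pools of size $\tau N$, together with tests and an integer $Y$ computed by the circuit, such that the following hold.
\begin{itemize}
\item[(i)] The circuit has size $O(N\log^3w)$.
\item[(ii)] At every point where the tests hold and both outstanding requests have error at most $\theta$,
$$Y=\sum_{p=1}^Nm_pg_p+O(K^2M\theta N).$$
\item[(iii)] The tests fail with probability $O(e^{-c_ws_1^{1/3}})$.
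\end{itemize}
\end{lemma}

\begin{proof}
Choose distinct players $A,B\notin\{i,j\}$. Both of them can compute every $g_p$. Put $\kappa:=(K-1)/2$.

\emph{Step 1: reduction to a sparse set of words.} Choose $\alpha\in\{0,\dots,K-1\}^N$ uniformly and put $\beta_p:=(\alpha_p+m_p)\bmod K$. Send $\alpha$ to each of the players $A,i,j$, and send $\beta$ to $B$. The circuit tests that $0\leq m_p\leq d$, that the three copies of $\alpha$ coincide, and that $\beta$ is given by this formula. Then
$$m_p=\beta_p-\alpha_p+K\omega_p,\qquad\text{where }\omega_p:=1_{\alpha_p+m_p\geq K}.$$
Players $A$ and $B$ test, respectively, that
$$\Bigl|\sum_p(\alpha_p-\kappa)g_p\Bigr|\leq\theta N\quad\text{and}\quad\Bigl|\sum_p(\beta_p-\kappa)g_p\Bigr|\leq\theta N.$$
Each of $\alpha$ and $\beta$ is uniform given the earlier data. So by Hoeffding's inequality these tests fail with probability $O(e^{-c_wN})$.

Divide $[N]$ into intervals of length $N_0$. In each interval select the $2d\tau^2$ indices with the largest $\alpha_p$, breaking ties by index. Let $W$ be the set of selected indices, listed interval by interval in this order. Thus $|W|=2dN/K$. The circuit tests that at most $\theta N$ indices $p\notin W$ have $\omega_p=1$. If $\omega_p=1$ then $\alpha_p\geq K-d$. The number of indices in an interval with $\alpha_p\geq K-d$ is binomial with mean $d\tau^2$, so it exceeds $2d\tau^2$ with probability at most $e^{-\tau^2}\leq\theta/2$. The intervals are independent, so this test also fails with probability $O(e^{-c_wN})$. Where all the tests so far hold,
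\begin{equation}\label{sparse}
\sum_pm_pg_p=K\sum_{p\in W}\omega_pg_p+O(KM\theta N).
\end{equation}

It remains to read $a_p$ and $b_p$ for $p\in W$. We carry out the next two steps twice, with independent randomness, for $(v,\bar v)=(i,j)$ and for $(v,\bar v)=(j,i)$.

\emph{Step 2: reduction to scattered digits.} For $z=(p,t)\in[N]\times[\tau]$, let $x(z)\in\{0,1\}$ be the $t$-th binary digit of the $p$-th word of vertex $v$. Put $\Gamma:=W\times[\tau]$. Players $A$ and $\bar v$ both see $v$, and both can list $\Gamma$ from $\alpha$.

Store the list of bits $\xi_z:=x(z)$, $z\in\Gamma$, as a secret. Choose independent uniform $\rho_z\in\{0,\dots,K-1\}$ for all $z\in[N]\times[\tau]$. Send the list $(\rho_z)_{z\in\Gamma}$ to $A$, and send the list of numbers
$$\rho'_z:=(\rho_z+2\xi_z-1)\bmod K,\qquad z\in\Gamma,$$
to $\bar v$. The circuit tests this relation. We also test that each of the four sums
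$$\sum_{z\in\Gamma}(\rho_z-\kappa)x(z),\quad\sum_{z\in\Gamma}(\rho'_z-\kappa)x(z),\quad\sum_{z\in\Gamma}(\rho_z-\kappa)\xi_z,\quad\sum_{z\in\Gamma}(\rho'_z-\kappa)\xi_z$$
has absolute value at most $\theta N$. The first is tested by $A$, the second by $\bar v$, and the other two by the circuit. By Hoeffding's inequality these tests fail with probability $O(e^{-c_wN})$.

Let $\Gamma^*$ be the set of $z\in\Gamma$ with $\rho_z\in\{0,K-1\}$. The integers $2\xi_z-1$ and $\rho'_z-\rho_z$ are equal outside $\Gamma^*$, and differ by at most $K$ on $\Gamma^*$. Also $(2\xi_z-1)(\xi_z-x(z))$ is the indicator of $\xi_z\neq x(z)$. Summing over $\Gamma$, we see that where the tests hold,
\begin{equation}\label{digits}
|\{z\in\Gamma:\xi_z\neq x(z)\}|\leq4\theta N+K\,|\{z\in\Gamma^*:\xi_z\neq x(z)\}|.
\end{equation}

\emph{Step 3: reduction to a request.} Divide $[N]$ into intervals of length $N_1$. Their products with $[\tau]$ are $4^h$ pools. In a given pool let $Z$ be the set of all positions with $\rho_z\in\{0,K-1\}$. Its size is binomial with mean $k/2$. Choose a list of $k$ independent uniform positions in the pool. Then apply to the list a permutation of the pool, chosen uniformly among those for which the set of listed positions either contains $Z$ or is contained in $Z$.

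The law of the resulting list is invariant under permutations of the pool, and its pattern of repetitions has not been changed. So it is again a list of independent uniform positions. These lists form a request $D$ of shape $(4^h,k)$. Its positions are independent of $\alpha$ and of all data that existed before Step 1.

The circuit tests that $(z,\xi_z)$ is an entry of $D$ for all but at most $\theta N$ elements $z\in\Gamma^*$. The number of repeated entries in a list is dominated by a binomial variable with mean $4k/K$. So by Chernoff's inequality, with probability at least $1-\theta/(2\tau)$ we have $|Z|\leq3k/4$ and the list has at least $3k/4$ distinct entries. In that case the list contains $Z$. The pools are independent, and each has $\tau N_1$ positions. Hence this test fails with probability $O(e^{-c_wN})$.

Apply Lemma \ref{shorten} to $D$, with the team consisting of the vertex $v$, the leader $B$, and the players $A,\bar v$. Its output is our outstanding request. Suppose that this request has error at most $\theta$ and that the tests hold. Then $\err(D)\leq2\theta$ by \eqref{parameters}. Since $D$ has $4\tau N/K\leq N$ entries, at most $3\theta N$ elements of $\Gamma^*$ have $\xi_z\neq x(z)$. By \eqref{digits}, only $O(K\theta N)$ of the bits $\xi_z$ are wrong.

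\emph{Step 4: conclusion.} For $p\in W$ let $\tilde a_p,\tilde b_p$ be the words with the digits $\xi_z$ from the two runs, and put
$$Y:=K\sum_{p\in W}\omega_p\,\phi(\tilde a_p,\tilde b_p).$$
Each wrong word changes $Y$ by at most $2KM$. So (ii) follows from \eqref{sparse}. Since $N\geq s_1$, (iii) follows by adding the failure probabilities above to those in Lemma \ref{shorten}.

For (i), Step 1 sorts each interval of $N_0$ items of $O(\log\tau)$ bits, and so has circuit size $O(N\log^3\tau)$. The test in Step 3 is done by sorting, in each pool, the entries of $D$ together with the pairs $(z,\xi_z)$, $z \in \Gamma$. There are $O(k)$ of these, each has $O(\tau)$ bits, and $\log k=O(\tau)$. Thus Steps 2--4, including Lemma \ref{shorten}, cost $O(\tau^3)$ gates for each element of $\Gamma$ or entry of $D$. There are $O(\tau N/K)=O(N/\tau^3)$ such elements and entries, which proves (i).

Finally we check that the construction is concealing. Condition on all earlier data. Player $B$ receives $\beta$, and the leader's messages for the two requests $D$. The positions of these requests are uniform, and independent of each other and of $\beta$. So Lemma \ref{shorten}(iii) shows that the messages to $B$ are jointly uniform. Each of $A,i,j$ receives $\alpha$. In each run such a player receives at most one of the lists $\rho,\rho'$, and each list is uniform given $\alpha$ and the other run. Their remaining messages and the outstanding positions are covered by Lemma \ref{shorten}(iii). No other player receives a message.
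\end{proof}

For the next lemma we need codes with good products. Write $*$ for the coordinatewise product, and $C^{*2}$ for the linear span of the products of two words of a code $C$. Garcia and Stichtenoth \cite{garcia} constructed, for every prime power $q$ and every $e\geq1$, a function field over $\F_{q^2}$ of genus less than $q^e$ with at least $(q-1)q^e$ rational places. Take $q=8$, fix a rational place $P_\infty$, and evaluate the Riemann--Roch space of $2\cdot8^eP_\infty$ at $6\cdot8^e$ other rational places. A non-zero function in the space of $4\cdot8^eP_\infty$ has at most $4\cdot8^e$ zeros. By the Riemann--Roch theorem we obtain a linear code $C\subseteq\F_{64}^{n}$ with
\begin{equation}\label{code}
n=6\cdot8^e,\qquad\dim C\geq8^e,\qquad C^{*2}\text{ has distance at least }n/3.
\end{equation}

\begin{lemma}[Halving a claim]\label{halve}
Let $\Phi$ be a $(1,L)$-claim, where $L\geq C_ws_1^2$ for a sufficiently large constant $C_w$. There is a concealing construction with a $(1,L/2)$-claim $\Phi'$, an intersection $\Lambda$ of local conditions, and $O(1)$ outstanding requests of shape $(1,s_1)$ in pools of size $O_w(L)$, such that the following hold.
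\begin{itemize}
\item[(i)] Every point of $\Phi'\cap\Lambda$ at which the outstanding requests have error at most $\theta$ lies in $\Phi$.
\item[(ii)] The set $\Phi\setminus(\Phi'\cap\Lambda)$ has probability $O(e^{-c_ws_1^{1/3}})$.
\end{itemize}
\end{lemma}

\begin{proof}
The first three steps only store secrets. They turn $\Phi$ into $O(L/w)$ congruences, a positive proportion of which fail at every point outside $\Phi$.

\emph{Step 1: encoding the circuit.} Append to the circuit a final AND gate, whose inputs are $1$ and the negation of the output. Then $\Phi$ says that this gate has value $0$. Let $t\leq L+1$ be the number of AND gates, listed in order of evaluation. Take a code as in \eqref{code}, with $e$ least such that $8^e\geq L+1$. Thus $6L\leq n=O(L)$. After permuting coordinates, there is an $\F_2$-linear map $\Enc:\F_2^t\to C$ whose first $t$ coordinates reproduce its argument.

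Let $u,u'\in\F_2^t$ be the vectors of left and right inputs of the AND gates at $X$. If $X\in\Phi$, then $z:=\Enc(u)*\Enc(u')$ lies in the group of words of $C^{*2}$ whose $t$-th coordinate vanishes. If $X\notin\Phi$, put $z:=0$. Store $z$ as a secret in this group, with shares $z_j$.

Assign each input of the circuit to a vertex that determines it, and treat the constant $1$ as an input assigned to vertex $0$. Fix an $\F_2$-linear map $\pi:\F_{64}\to\F_2$ with $\pi(1)=1$. Each entry of $u$ or $u'$ is a sum of circuit inputs and of outputs of earlier AND gates. Define $u_j,u'_j\in\F_2^t$ by the same sums, with two changes. Inputs not assigned to $j$ are replaced by $0$, and the output of the $r$-th AND gate is replaced by $\pi((z_j)_r)$. These vectors are functions of vertex $j$. Consider the equation
\begin{equation}\label{product}
\Bigl(\sum_j\Enc(u_j)\Bigr)*\Bigl(\sum_j\Enc(u'_j)\Bigr)=\sum_jz_j.
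\end{equation}
It holds in the system whenever $X\in\Phi$. Conversely, suppose that it holds at some point. Its first $t$ coordinates show, by induction on $r$, that $\sum_j(z_j)_r$ is the true value of the $r$-th AND gate at that point. For $r=t$ this value is $0$, so the point lies in $\Phi$. Both sides of \eqref{product} belong to $C^{*2}$. Hence at every point outside $\Phi$ the equation fails in at least $n/3$ coordinates.

\emph{Step 2: packing.} Every coordinate of \eqref{product} is the same Boolean condition on $18(d+1)$ bits, of which $18$ are functions of each vertex. Let $\Pi$ be the multilinear integer polynomial which is $0$ when this condition holds and $1$ when it fails. Let $N$ be the least number of the form $4^hN_1$ with $wN\geq n$. If $C_w$ is large, then $wN\leq4n$ and $2^h\geq s_1$.

Pad \eqref{product} with zero coordinates to length $wN$, and divide the coordinates into $N$ groups of $w$. Match the coordinates in each group with the $w$ prime factors of $M$. By the Chinese remainder theorem, the $p$-th group gives a vector $y_p\in(\Z/M\Z)^{18(d+1)}$ which reduces modulo each prime to the bits of the corresponding coordinate. Each entry of $y_p$ is a function of one vertex. We have $\Pi(y_p)=0$ exactly when all $w$ conditions in the group hold. So at every point outside $\Phi$, we have $\Pi(y_p)\neq0$ for at least $N/12$ values of $p$.

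\emph{Step 3: sharing the arithmetic.} Fix a straight-line program for $\Pi$. Its lines are inputs, the constant $1$, and sums, differences or products of two distinct earlier lines. Its length depends only on $d$. For each $p$ and each line, store the value $y$ of that line at $y_p$ as a secret in $\Z/M\Z$, with shares $y^{(l)}$. Associate congruences to the lines as follows.
\begin{itemize}
\item For an input $\bar y$ determined by a vertex $v$, take $\sum_l(y^{(l)}-1_{l=v}\bar y)=0$. The constant $1$ is treated as an input.
\item For $y=y_1\pm y_2$, take $\sum_l(y^{(l)}-y_1^{(l)}\mp y_2^{(l)})=0$.
\item For $y=y_1y_2$, store each product $y_1^{(i)}y_2^{(j)}$ with $i\neq j$ as a further secret in $\Z/M\Z$, with shares $f_{ij}^{(l)}$. Take
$$y_1^{(i)}y_2^{(j)}=\sum_lf_{ij}^{(l)}\quad(i\neq j),\qquad\sum_l\Bigl(y^{(l)}-y_1^{(l)}y_2^{(l)}-\sum_{i\neq j}f_{ij}^{(l)}\Bigr)=0.$$
\item For the output line, take in addition $\sum_ly^{(l)}=0$.
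\end{itemize}
We obtain $\nu=O(1)$ families of congruences, each of the form
\begin{equation}\label{family}
a_pb_p\equiv\sum_{l\in J}c_{l,p}\pmod M,\qquad p\in[N].
\end{equation}
Here $a_p$ and $b_p$ are functions of two distinct vertices fixed for the family, and $c_{l,p}$ is a function of vertex $l$. In the linear families $a_p=b_p=0$. We represent all residues in $\{0,\dots,M-1\}$.

If all the congruences with index $p$ hold, then $\Pi(y_p)=0$. So at every point outside $\Phi$, some family fails for at least $N/(12\nu)$ indices.

On the other hand, condition on any outcome of Step 1 with $X\in\Phi$. Then all the congruences hold. Moreover, within a family, the tuples $(a_p,b_p,c_{0,p},\dots,c_{d,p})$ are independent over $p$, and have a common law which does not depend on the outcome. Indeed $a_p,b_p$ are either zero or independent and uniform, and given these the $c_{l,p}$ are uniform subject to \eqref{family}.

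\emph{Step 4: the sum of squares.} We treat each family separately, by the convexity argument of Behrend \cite{behrend}. Put $g_{l,p}:=-c_{l,p}$ for $0\leq l\leq d$, and $g_{d+1,p}:=(a_pb_p\bmod M)$. If $X\in\Phi$, then the \emph{carry}
$$m_p:=-\frac1M\sum_{l=0}^{d+1}g_{l,p}$$
belongs to $\{0,\dots,d\}$. If $X\notin\Phi$, put $m_p:=0$. Store $m$ as a secret. At an arbitrary point define
\begin{equation}\label{squares}
\begin{split}
\Delta&:=\sum_p\Bigl(\sum_lg_{l,p}+Mm_p\Bigr)^2\\
&\phantom{:}=\sum_{l,l'}\sum_pg_{l,p}g_{l',p}+2M\sum_l\sum_pm_pg_{l,p}+M^2\sum_pm_p^2.
\end{split}
\end{equation}
Whatever the value of $m$, the number of failures of \eqref{family} is at most $\Delta$. In the system, $\Delta=0$ whenever $X\in\Phi$.

For fixed $l,l'$, the products $g_{l,p}g_{l',p}$ depend on at most three vertices. Since $d\geq3$, some player sees all of these. Let this player test that
$$\Bigl|\sum_pg_{l,p}g_{l',p}-\mu_{ll'}N\Bigr|\leq\theta N,$$
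where $\mu_{ll'}$ is the mean of $g_{l,p}g_{l',p}$ under the common law from Step 3. By Hoeffding's inequality, given $X\in\Phi$ this test fails with probability $O(e^{-c_wN})$.

For each $l$ apply Lemma \ref{weighted} to $\sum_pm_pg_{l,p}$, and call the resulting integer $Y_l$. For $l\leq d$ we use the vertex $l$ with the words $c_{l,p}$, and any other vertex with zero words. Put
$$\tilde\Delta:=N\sum_{l,l'}\mu_{ll'}+2M\sum_lY_l+M^2\sum_pm_p^2.$$
Suppose that the tests so far hold and that the outstanding requests have error at most $\theta$. Then \eqref{squares} and \eqref{parameters} give
$$|\tilde\Delta-\Delta|=O(K^2M^2\theta N)\leq\frac N{30\nu}$$
for large $w$. As its last test, the circuit checks that $\tilde\Delta\leq N/(30\nu)$. This compares an integer that it can compute with a fixed threshold.

Let $\Phi'$ consist of all the circuit tests, and $\Lambda$ of all the local conditions, over all the families. At a point as in (i), every family has $\Delta\leq N/(15\nu)<N/(12\nu)$. So the point lies in $\Phi$ by Step 3. In the system the requests have no errors. Hence if $X\in\Phi$ and the earlier tests hold, then so does the last one, and (ii) follows. The construction is a succession of concealing ones. Finally, the size of $\Phi'$ is
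$$O(N\log^3w)=O\Bigl(\frac{L\log^3w}{w}\Bigr),$$
where the implied constant depends only on $d$. This is at most $L/2$ for large $w$.
\end{proof}

We now fix $w$, so that all constants depend only on $d$.

\begin{proof}[Proof of Lemma \ref{compression}]
Let $C_1\geq k$ be a large constant. Let $s$ be the least power of two with $s\geq C_1/\gamma$, and let $s_1$ be the least power of two with $s_1\geq(s\log2L)^6$. Starting from the given claim $\Phi_0$, apply Lemma \ref{halve} repeatedly. This gives claims $\Phi_1,\dots,\Phi_t$, where $t\leq\log L$ and $\Phi_t$ has size $O(s_1^2)$. It leaves $O(\log2L)$ outstanding requests, whose positions have $O(\log2L)$ bits. There are only $O(1)$ possible teams. For each team that occurs, apply Lemma \ref{settle} to all of its outstanding requests.

We check that the result is a system. Fix a player $I$. The applications of Lemma \ref{halve} were concealing. So after them, the view of $I$ and the positions of all outstanding requests whose leader is not $I$ are jointly uniform. If $I$ has the role $Q$ or $R$ in a team, then $I$ is not its leader and sees its vertex. Different teams have disjoint sets of requests. Hence Lemma \ref{settle}(iii), applied to each team in turn, shows that the final view of $I$ is uniform.

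Let $\Psi_1$ be the intersection of $\Phi_t$ with the circuit tests from Lemma \ref{settle}. It is a $(1,(\gamma^{-1}\log2L)^{O(1)})$-claim. Let $\Psi_2$ be the intersection of the two-vertex claims from that lemma. It is a $(2,O(1/\gamma))$-claim. Let $\Lambda$ be the intersection of all the local conditions that were imposed.

At a point of $\Psi_1\cap\Psi_2\cap\Lambda$, every outstanding request has error
$$O\bigl(s_1^{-1/3}\log2L+s^{-1/3}\bigr)=O(s^{-1/3})\leq\theta,$$
provided $C_1$ is large. Lemma \ref{halve}(i) then shows that the point lies successively in $\Phi_{t-1},\dots,\Phi_0$. Finally, by Lemma \ref{halve}(ii) and Lemma \ref{settle}(ii), the set $\Phi_0\setminus(\Psi_1\cap\Psi_2\cap\Lambda)$ has probability
$$O\bigl(e^{-cs_1^{1/3}}\log2L+e^{-s^{1/3}/4}\bigr)$$
for some constant $c>0$. This is at most $\gamma$ when $C_1$ is large. This proves Lemma \ref{compression}, and with it Theorem \ref{main} and Corollary \ref{general}.
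\end{proof}

\end{document}
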